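\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}\newcommand{\sph}{{\mathbb S}}
\newcommand{\an}{{\mathcal O}}\newcommand{\sm}{{\mathcal E}}
\newcommand{\I}{{\mathcal I}}\newcommand{\V}{{\mathcal V}}
\newcommand{\D}{{\mathcal D}}\newcommand{\G}{{\mathcal G}}
\newcommand{\Sy}{{\mathscr S}}\newcommand{\A}{{\mathscr A}}
\newcommand{\gtm}{{\mathfrak m}}\newcommand{\gtp}{{\mathfrak p}}
\newcommand{\gta}{{\mathfrak a}}
\newcommand{\id}{\operatorname{id}}\newcommand{\cl}{\operatorname{Cl}}
\newcommand{\pr}{\operatorname{pr}}\newcommand{\veps}{\varepsilon}
\newcommand{\step}[2]{\par\smallskip\noindent{\bf Step #1.} {\em #2}}

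\begin{document}
\title[Globalization of locally analytic and locally algebraic sets]{On the globalization of locally analytic and locally algebraic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend to singular sets the theorems of Whitney, Morrey--Grauert and Nash on analytic and algebraic structures on smooth manifolds. If a closed subset $X$ of a real analytic manifold $M$ is locally $C^\infty$ diffeomorphic to coherent analytic sets, then \emph{a small diffeomorphism of $M$ takes $X$ onto a coherent, hence globally defined, analytic set}. The smooth type of $X$ determines this set up to analytic isomorphism. Apart from coherence, which cannot be dropped, nothing is assumed about the singularities. If $X$ is compact and the local models are algebraic, \emph{$X$ is diffeomorphic to a union of connected components of a real algebraic set}.

We prove the corresponding results for maps and sheaves of ideals, and so characterize the sets that a diffeomorphism can make global semianalytic. In the complex setting we show that \emph{every relatively compact open subset of a locally algebraic reduced Stein space is biholomorphic to an open subset of an affine algebraic variety}.
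\end{abstract}
\maketitle

\section{Introduction}\label{s1}

Let $M$ be a real analytic manifold. A subset of $M$ that has analytic equations near each point may have no non-trivial global equation. This led Cartan \cite{c} to single out the zero sets of global analytic functions, now called \emph{$C$-analytic sets}. Every coherent analytic set is of this kind. The same distinction appears for inequalities. A \emph{global semianalytic set} is a finite boolean combination of sets $\{f>0\}$ with $f\in\an(M)$, and Acquistapace, Broglia and Fernando \cite{abf} developed the theory of the locally finite unions of such sets, the \emph{$C$-semianalytic sets}. See \cite{abf2} for an account of the subject.

These theories start from a fixed analytic structure. For manifolds one can pass from local to global data much earlier, when the local pieces are glued only by smooth (that is, $C^\infty$) maps. Every smooth manifold has an analytic structure (Whitney \cite{w1}). This structure is unique up to isomorphism (Morrey \cite{mo}, Grauert \cite{g}). Every compact connected smooth manifold is diffeomorphic to a connected component of a real algebraic set (Nash \cite{n}). For singular sets one is led to three questions. Is a set with analytic local models diffeomorphic to a globally defined analytic set? Is that set unique? Do algebraic local models yield a global algebraic one?

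As far as we know, answers were available only under restrictions on the singularities. Tognoli \cite{t} proved approximation theorems for functions on a given coherent space. Shiota \cite{sh} studied when a smooth function is equivalent to an analytic one, under hypotheses on its critical points such as finiteness of the Milnor numbers. Fichou and Shiota \cite{fs} showed that smooth right equivalence implies analytic right equivalence for functions with normal crossing singularities. The global algebraicity of compact analytic sets and functions was investigated by Bochnak, Kucharz and Shiota \cite{bks} and by Kucharz \cite{k}, chiefly for isolated singularities. In the complex case, relatively compact open subsets of a Stein manifold are algebraic (Stout \cite{st}, Demailly--Lempert--Shiffman \cite{dls}), and Lempert \cite{l} extended this to Stein spaces with isolated singularities.

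Non-isolated singularities have moduli that are functions. For Whitney's four sheets $xy(y-x)(y-\lambda(t)x)=0$, the cross-ratio $\lambda$ is a smooth invariant \cite{w2}. Approximating the equations of such a set generally changes its smooth type. Nevertheless, all three questions have positive answers.

\subsection{Main results}

Two subsets of manifolds are \emph{diffeomorphic} if there is a bijection between them such that it and its inverse extend locally to smooth maps. Closeness of maps refers to the Whitney $C^\infty$ topology.

\subsubsection{Analytic and algebraic models of singular sets}

\begin{thm}[Whitney--Grauert theorem for singular sets]\label{sets}
\leavevmode
\begin{itemize}
\item[(i)] Let $X$ be a closed subset of a real analytic manifold $M$. Assume that each point of $X$ has an open neighborhood in $X$ diffeomorphic to a coherent analytic set. Then there are smooth diffeomorphisms of $M$, arbitrarily close to the identity, that take $X$ onto a coherent analytic set, in particular onto a $C$-analytic set.
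\item[(ii)] Diffeomorphic coherent analytic sets are analytically isomorphic.
\end{itemize}
\end{thm}

Coherence is needed in (i). In Example \ref{ex} we give an analytic subset of $\R^3$ that no diffeomorphism makes $C$-analytic.

\begin{thm}[Nash theorem for singular sets]\label{nashsets}
Let $X\subset\R^n\subset\sph^n$ be compact. Assume that each point of $X$ has an open neighborhood in $X$ diffeomorphic to an open subset of a real algebraic set, and that this subset is coherent as an analytic set. Then there are smooth diffeomorphisms of $\sph^n$, arbitrarily close to the identity, that take $X$ onto a Nash set. In particular, $X$ is diffeomorphic to a union of connected components of a real algebraic set.
\end{thm}

\begin{thm}[Algebraization of Stein spaces]\label{stein}
For a reduced Stein space $X$ the following assertions are equivalent:
\begin{itemize}
\item[(i)] Each point of $X$ has a neighborhood biholomorphic to an open subset of an algebraic variety.
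\item[(ii)] Each relatively compact open subset of $X$ is biholomorphic to an open subset of an affine algebraic variety.
\end{itemize}
\end{thm}

Varieties may be reducible here. Condition (i) holds for isolated singularities by Artin \cite{a2}, so Theorem \ref{stein} contains Lempert's result. Condition (i) fails for some of Whitney's examples \cite{w2}.

\subsubsection{Maps and sheaves of ideals}

A \emph{system} $\Sy=(F,\{\I_j\}_j)$ on a smooth manifold $M$ consists of a smooth map $F:M\to\R^p$, where $p\geq0$, and a family of sheaves of ideals $\I_j$ of the sheaf $\sm$ of smooth functions. The family must be locally finite: near each point all but finitely many $\I_j$ equal $\sm$. Systems pull back under smooth maps. An \emph{isomorphism} $(M,\Sy)\to(M',\Sy')$ is a diffeomorphism $\varphi$ with $\varphi^*\Sy'=\Sy$.

A system on an analytic manifold is \emph{analytic} if $F$ is analytic and each $\I_j$ is locally generated by finitely many analytic functions. A system on a Nash manifold is \emph{Nash} if $F$ is Nash and each $\I_j$ is generated by finitely many global Nash functions. A system on a smooth manifold is \emph{locally analytic} (resp.\ \emph{locally Nash}) if each point lies in a smooth chart in which the system is analytic (resp.\ Nash). The changes of charts are only required to be smooth.

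\begin{thm}[Existence]\label{exist}
Let $\Sy$ be a locally analytic system on a real analytic manifold $M$. There are smooth diffeomorphisms $\varphi$ of $M$, arbitrarily close to the identity, such that $\varphi^*\Sy$ is analytic.
\end{thm}

\begin{thm}[Uniqueness]\label{unique}
Every smooth isomorphism between analytic systems is isotopic, through smooth isomorphisms, to an analytic isomorphism. If the manifolds are compact, it is a limit of analytic isomorphisms.
\end{thm}

\begin{thm}[Algebraization]\label{nash}
Let $\Sy$ be a locally Nash system on a compact Nash submanifold $M\subset\R^n$. There are smooth diffeomorphisms $\varphi$ of $M$, arbitrarily close to the identity, such that $\varphi^*\Sy$ is Nash. If $\Sy$ is analytic, $\varphi$ can be chosen analytic.
\end{thm}

The ideals need not be radical or real, and their zero sets need not be coherent.

\subsubsection{Globally defined sets up to diffeomorphism}

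Theorem \ref{exist}, applied to a map alone, gives at once the following.

\begin{cor}
A subset $S$ of a real analytic manifold $M$ can be taken by a smooth diffeomorphism of $M$ onto a global semianalytic set (resp.\ a $C$-analytic set) if and only if there is a locally analytic map $F=(f_1,\ldots,f_p)$ such that $S$ is a boolean combination of the sets $\{f_i>0\}$ (resp.\ $S=\{F=0\}$).
\end{cor}

By \cite[\S3.1]{abf} the same diffeomorphism makes the closure, the interior and the connected components of $S$ $C$-semianalytic.

\subsection{Structure of the article}

Section \ref{s2} collects the classical results that we use. In Section \ref{s3} we show that a smooth isomorphism between analytic systems can be deformed near each point into an analytic one, along the vector fields that preserve the system. In Section \ref{s4} we prove that local deformability implies deformability near any compact set. Theorems \ref{sets}, \ref{exist} and \ref{unique} follow in Section \ref{s5}. Section \ref{s6} contains the proofs of Theorems \ref{nashsets}, \ref{stein} and \ref{nash}. There local algebraicity is turned into a linear condition on K\"ahler differentials, which globalizes.

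Several tools are borrowed. The flows of Section \ref{s4} are versions of Gromov's sprays \cite{gr} and of the bi-submersions of Androulidakis and Skandalis \cite{as}. Lemma \ref{var} is the variation equation familiar from Lie algebroids \cite{cf}. Gluing one chart at a time is classical for manifolds \cite[Ch.2]{h}, and families are trivialized by the path method of Thom, Mather and Moser. The use of Popescu's theorem for global approximation goes back to Lempert \cite{l} and to Coste, Ruiz and Shiota \cite{crs}.

\section{Preliminaries on analytic and differentiable functions}\label{s2}

Manifolds are Hausdorff, second countable and without boundary. An \emph{analytic structure} on a smooth manifold is always compatible with its smooth structure. A function is \emph{flat} on a set if its Taylor series vanishes at each point of that set.

\subsection{Real analytic manifolds}\label{man}
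A real analytic manifold has a Stein complexification and a closed analytic embedding in some $\R^N$, and Cartan's Theorems A and B hold on it \cite{c,g}. Analytic maps between such manifolds are dense in the smooth ones, and diffeomorphisms form an open set \cite[Ch.2]{h}. We refer to \cite{bm} for semianalytic and subanalytic sets, in particular for \L ojasiewicz's inequality.

We also use an elementary fact. If $A_1,A_2$ are closed and $O$ is an open neighborhood of $A_1\cap A_2$, then $A_1$ and $A_2$ have open neighborhoods whose intersection lies in $O$.

\subsection{Ideals of differentiable functions}
Besides Whitney's extension theorem, we need the following results of \L ojasiewicz and Malgrange \cite[Ch.I, IV, VI]{ma}.
\begin{itemize}
\item[(M1)] The rings $\sm_x$ and $\widehat\an_x$ are faithfully flat over $\an_x$.
\item[(M2)] Let $A$ be an analytic matrix and $g$ a smooth vector on an open subset of $\R^n$. If $Au=g$ has a formal solution at each point, it has a smooth solution. In particular, if $\delta\neq0$ is an analytic germ, a smooth germ flat on $\{\delta=0\}$ is divisible by $\delta$, and the quotient is flat on $\{\delta=0\}$.
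\item[(M3)] If $Y,Y'$ are analytic sets, a function flat on $Y\cap Y'$ is the sum of a function flat on $Y$ and a function flat on $Y'$.
\item[(M4)] If $X$ is a coherent analytic set, the sheaf $\I(X)$ of smooth functions vanishing on $X$ is generated by the analytic functions vanishing on $X$ \cite[VI.3.10]{ma}.
\item[(M5)] A smooth $d$-dimensional submanifold contained in a $d$-dimensional analytic set is an analytic submanifold \cite[VI.3.11]{ma}.
\end{itemize}
By (M1), the ideals of an analytic system are $\I_j=I_j\sm$, where $I_j:=\I_j\cap\an$ is coherent.

\subsection{Artin approximation}
A formal solution of analytic equations agrees to any prescribed order with a convergent solution \cite{a1}.

\begin{lem}\label{artin}
Let $\varphi$ be a germ of smooth isomorphism between analytic systems. There is a germ of analytic isomorphism with the same $1$-jet as $\varphi$ at the base point.
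\end{lem}
\begin{proof}
Let $f_j,f_j'$ be columns of generators of the finitely many proper ideals $I_j,I_j'$. The equations $F'(\psi)=F$, $f'_j(\psi)=P_jf_j$, $f_j=Q_jf_j'(\psi)$ in the unknowns $\psi,P_j,Q_j$ have a formal solution in which $\psi$ is the Taylor series of $\varphi$. Approximate it to first order by a convergent solution.
\end{proof}

\subsection{Analytic functions on compact sets}\label{rings}
Let $K$ be a compact connected real analytic manifold or a closed ball in $\R^n$ or $\C^n$, and let $B$ be the ring of germs of analytic functions along $K$. Then $B$ is a regular excellent ring whose maximal ideals are those of the points of $K$ (see \cite{f} and \cite[Th.102]{m}). The excellent rings $B_{\gtm_x}$ and $\an_x$ have the same completion, so $B_{\gtm_x}\to\an_x$ is regular and faithfully flat \cite[33.B]{m}; compare \cite[\S2.6]{abf}. We will apply two theorems to these rings.
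\begin{itemize}
\item[(AR)] If $N'\subset N$ are finitely generated modules over an excellent ring, there is $c$ such that $\gtm^kN\cap N'\subset\gtm^{k-c}N'$ for all maximal ideals $\gtm$ and all $k\geq c$ (Duncan--O'Carroll \cite{do}).
\item[(P)] If $A\to A'$ is a regular homomorphism of noetherian rings, $A'$ is a filtered colimit of smooth $A$-algebras (Popescu \cite{p}).
\end{itemize}

\subsection{Homotopies along vector fields}\label{hom}
Let $M,N$ be real analytic manifolds and let $E\subset M\times N$ be open. We consider sections of the projection $E\to M$. Let $\V$ be a coherent sheaf of analytic vector fields on $E$ that are \emph{vertical}, that is, tangent to the fibers. Assume that $\V$ is closed under the Lie bracket.

A \emph{$\V$-homotopy} over an open set $V\subset M$ is a smooth family of sections $(s_t)_{t\in[0,1]}$ such that, locally on $V\times[0,1]$,
$$
\partial_ts_t(x)=\sum_ju_j(x,t)\,\xi_j(s_t(x))
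$$
for some smooth functions $u_j$ and local sections $\xi_j$ of $\V$. Being $\V$-homotopic is an equivalence relation. Homotopies can be \emph{cut off}: if $s_0$ is defined over $M$ and $\chi:V\to[0,1]$ is smooth with compact support, then $s_{\chi(x)t}(x)$, extended by $s_0$, is a $\V$-homotopy over $M$.

\begin{lem}\label{inv}
Let $s_t$ be a $\V$-homotopy. If $\V$ annihilates a function $g$, then $g\circ s_t$ does not depend on $t$. If $\gta$ is a coherent ideal with $\V\gta\subset\gta$, then the ideal $s_t^*\gta\subset\sm$ does not depend on $t$.
\end{lem}
\begin{proof}
The first assertion is clear. If $f$ is a column of local generators of $\gta$, then locally $\partial_t(f\circ s_t)=A(x,t)(f\circ s_t)$ with $A$ smooth. So for nearby values of $t$ the columns $f\circ s_t$ differ by an invertible smooth matrix.
\end{proof}

For an analytic system $\Sy$ define
$$
\Theta_\Sy:=\{\xi\ \text{analytic vector field}:\ \xi F=0\text{ and }\xi I_j\subset I_j\text{ for all }j\}.
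$$
If $f_{j1},\ldots,f_{jr_j}$ are local generators of $I_j$, then $\Theta_\Sy$ is the kernel of the $\an$-linear map
\begin{equation}\label{kernel}
\xi\mapsto(\xi F,(\xi f_{ji})_{j,i})\in\an^p\oplus\bigoplus\nolimits_j(\an/I_j)^{r_j}.
\end{equation}
Hence $\Theta_\Sy$ is coherent, and it is clearly closed under brackets. By (M1) it generates the smooth fields and the formal fields that satisfy the same conditions.

Maps from $M$ to a manifold $M'$ with an analytic system $\Sy'$ are sections of $M\times M'\to M$. A \emph{$\Theta_{\Sy'}$-homotopy} of maps is a $\V$-homotopy for the sheaf $\V$ generated by $\Theta_{\Sy'}$. By Lemma \ref{inv} the pull-back of $\Sy'$ is constant along it.

\section{Local structure of smooth isomorphisms}\label{s3}

\begin{thm}\label{local}
Let $\varphi:(M,\Sy)\to(M',\Sy')$ be a smooth isomorphism of analytic systems. Each point of $M$ has a neighborhood on which $\varphi$ is $\Theta_{\Sy'}$-homotopic to an analytic map.
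\end{thm}

Let $\psi$ be the analytic germ given by Lemma \ref{artin}. If $\varphi\circ\psi^{-1}$ is homotopic to the identity, then $\varphi$ is homotopic to $\psi$. So we fix an analytic system $\Sy$ near a closed ball centered at $0\in\R^n$, with interior $U$, and we write $\Theta:=\Theta_\Sy$. Let $\G$ be the group of germs at $0$ of smooth automorphisms $\varphi$ of $\Sy$ with $\varphi(0)=0$ and $D\varphi(0)=\id$. Write $\varphi\sim\varphi'$ if the two germs are $\Theta$-homotopic near $0$. We must show that $\varphi\sim\id$ for all $\varphi\in\G$. Note that
\begin{equation}\label{left}
\theta\sim\id\quad\Longrightarrow\quad\varphi=\theta\circ(\theta^{-1}\circ\varphi)\sim\theta^{-1}\circ\varphi.
\end{equation}
We will make $\varphi-\id$ flat on larger and larger analytic germs $Y\ni0$. Neighborhoods of $0$ are shrunk without mention.

\subsection{Terms of higher order}

\begin{lem}\label{log}
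Assume that $\varphi\in\G$ has the $1$-jet of the identity at each point of the analytic germ $Y$. Then there is $\theta\in\G$ such that $\theta\sim\id$ and $\theta-\varphi$ is flat on $Y$.
\end{lem}
\begin{proof}
For $x\in Y$ the operator $\Delta:=\varphi^*-1$ on $\widehat\an_x$ maps $\widehat\gtm_x^i$ into $\widehat\gtm_x^{i+1}$. So $\log\varphi^*=\sum_{i\geq1}(-1)^{i+1}\Delta^i/i$ is a derivation of $\widehat\an_x$ whose exponential is $\varphi^*$. It annihilates $F$ and preserves the ideals, because $\Delta$ does. Thus it belongs to $\Theta_x\widehat\an_x$.

The partial sums of this series, applied to the coordinate functions, are smooth near $Y$, and the $i$th term vanishes to order $i+1$ on $Y$. By Whitney's extension theorem there is a smooth vector field $\eta$ whose Taylor series at each $x\in Y$ is $\log\varphi^*$.

Let $\xi_1,\ldots,\xi_m$ generate $\Theta$ and let $q$ be an analytic function with zero set $Y$. The coherent sheaves ${\mathcal T}_i:=\{v:\ q^iv\in\Theta\}$ increase with $i$, so ${\mathcal T}_c={\mathcal T}_{c+1}$ on some neighborhood of $0$ for some $c$. Fix this neighborhood. Call a smooth field on it \emph{good} if its Taylor series at each $x\in Y$ lies in $\Theta_x\widehat\an_x$. By (M2) a good field can be written as $\sum_ja_j\xi_j+q^{c+1}w$ with $a_j,w$ smooth. Then $q^{c+1}w$ is good, and by (M1) so is $q^cw$. Hence each good field has the form $\sum_ja_j\xi_j+qv$ with $v$ good. Iterating,
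$$
\eta=\sum_j(a_{j0}+qa_{j1}+\cdots+q^ia_{ji})\xi_j+q^{i+1}v_i\qquad\text{for all }i.
$$
By Whitney's theorem there are smooth functions $a_j$ with Taylor series $\sum_iq^ia_{ji}$ at the points of $Y$. The field $\sum_ja_j\xi_j$ differs from $\eta$ by a field flat on $Y$. Its flow is a $\Theta$-homotopy, and its time-one map $\theta$ has the same Taylor series as $\varphi$ at each point of $Y$.
\end{proof}

\subsection{Paths of jets}
For a vector field $\zeta$ on $U$, let $\zeta^{(1)}(y,L):=(\zeta(y),D\zeta(y)L)$ be its prolongation to $U\times{\rm GL}_n(\R)$. Put
$$
\D(y,L):=\{\zeta^{(1)}(y,L):\ \zeta\in\Theta_y\}.
$$
Let $\gamma:(\R^n,0)\to U$ be a germ of diffeomorphism in the variables $z$. We denote by $[\gamma^*\Sy]_k$ the class of $F\circ\gamma$ modulo $(z)^{k+1}$, together with the images of the ideals $\gamma^*\I_j$ in $\R[z]/(z)^{k+1}$. It depends only on the $k$-jet of $\gamma$.

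\begin{lem}\label{jets}
There is $k\geq1$ with the following property. Let $\gamma_t:(\R^n,0)\to U$ be an analytic family of germs of diffeomorphisms such that $[\gamma_t^*\Sy]_k$ does not depend on $t$. Put $p_t:=(\gamma_t(0),D\gamma_t(0))$. Then $\partial_tp_t\in\D(p_t)$, and $\dim\D(p_t)$ does not depend on $t$.
\end{lem}
\begin{proof}
Apply (AR) to the image of \eqref{kernel} over the ring of the closed ball, and put $k:=c+2$. Then for every $y\in U$, an analytic field $v$ at $y$ with
\begin{equation}\label{almost}
vF\equiv0\bmod\gtm_y^k\quad\text{and}\quad vI_j\subset I_j+\gtm_y^k\ \text{ for all }j
\end{equation}
is congruent modulo $\gtm_y^2$ to an element of $\Theta_y$. So $\dim\D(y,L)$ is the dimension of the space of $1$-jets of solutions of \eqref{almost}. Condition \eqref{almost} involves $\Sy$ only modulo $\gtm_y^{k+1}$. Hence $\gamma_t\circ\gamma_{t'}^{-1}$ matches its solutions at $\gamma_{t'}(0)$ with those at $\gamma_t(0)$, and $\dim\D(p_t)$ is constant.

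Let $v_t:=(\partial_t\gamma_t)\circ\gamma_t^{-1}$, so that $\partial_tp_t=v_t^{(1)}(p_t)$. If $f$ is a section of $I_j$, the $k$-jet of $f\circ\gamma_t$ lies in the image of $\gamma_t^*\I_j$, which is a fixed vector space. So does its derivative in $t$, the $k$-jet of $(v_tf)\circ\gamma_t$. Similarly the $k$-jet of $(v_tF)\circ\gamma_t$ vanishes. Thus $v_t$ satisfies \eqref{almost} at $\gamma_t(0)$, and $\partial_tp_t\in\D(p_t)$.
\end{proof}

\subsection{Terms of first order}

\begin{lem}\label{first}
Let $Y\neq\{0\}$ be an analytic germ at $0$. There is an analytic germ $Z$ with $0\in Z\subsetneq Y$ that has the following property. If $\varphi\in\G$ and $\varphi-\id$ is flat on $Z$, there is $\theta\in\G$ with $\theta\sim\id$ that has the same $1$-jet as $\varphi$ at each point of $Y$.
\end{lem}
\begin{proof}
Let $Y_1$ be an irreducible component of $Y$, with prime ideal $\gtp\subset\an_0$ and dimension $d\geq1$. By the Jacobian criterion there are $\delta_0\notin\gtp$ with $\delta_0(0)=0$, germs $g_1,\ldots,g_{n-d}\in\gtp$, and vector fields $N_1,\ldots,N_{n-d}$ with coefficients in $\an_0[1/\delta_0]$, such that $(N_ig_j)$ is the identity matrix and
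\begin{equation}\label{piece}
Y\setminus\{\delta_0=0\}=Y_1\setminus\{\delta_0=0\}=\{g_1=\cdots=g_{n-d}=0\}\setminus\{\delta_0=0\}.
\end{equation}

\step{1}{Parametrization of the $1$-jets of flows.}
Generators of $\Theta$, together with their products by the coordinate functions, form a finite family $\{\zeta_j\}$ whose prolongations span $\D$ everywhere. Consider the matrix with columns $\zeta_j^{(1)}(x,\id)$. Among its minors that are not in $\gtp$, choose one $\delta_1$ of maximal size $r$ (if $r=0$, put $\delta_1:=1$). Say that it involves $\zeta_1,\ldots,\zeta_r$ and the coordinates given by a projection $\pi:\R^{n+n^2}\to\R^r$. Then $\dim\D(x,\id)=r$ for $x\in Y_1\setminus\{\delta_1=0\}$.

For small $b\in\R^r$ let $\psi_b$ be the time-one flow of $\sum_{j\leq r}b_j\zeta_j$. It preserves $\Sy$. Put $p(x,b):=(\psi_b(x),D\psi_b(x))$. Then
$$
\pi p(x,\delta_1(x)c)=\pi(x,\id)+\delta_1(x)J(x)c+\delta_1(x)^2Q(x,c),
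$$
where $\det J=\delta_1$ and $Q=O(|c|^2)$ is analytic. We argue as in Tougeron's implicit function theorem \cite[Ch.III]{to}. Let $J^*$ be the adjugate matrix of $J$. For $w\in\R^{n+n^2}$ the equation $c+J^*Q(x,c)=J^*\pi w$ has an analytic solution $c(x,w)$ near $(0,0)$ with $c(x,0)=0$. Define
$$
\beta(x,w):=\delta_1(x)c(x,w),\qquad H(x,w):=p(x,\beta(x,w))-(x,\id)-\delta_1(x)^2w.
$$
These maps are analytic, $\beta(x,0)=0$ and $\pi H=0$.

Let $k$ be as in Lemma \ref{jets}. For a polynomial map $\tau:\R^n\to\R^n$ of degree $\leq k$ put
$$
\gamma_{x,\tau}(z):=x+z+\delta_1(x)^2\tau(z),\qquad w(\tau):=(\tau(0),D\tau(0)).
$$
The $1$-jet of $\gamma_{x,\tau}$ at $0$ is $(x,\id)+\delta_1(x)^2w(\tau)$. We restrict $(x,\tau)$ to a small product of closed balls, and we call it \emph{admissible} if $[\gamma_{x,\tau}^*\Sy]_k=[\gamma_{x,0}^*\Sy]_k$. This condition is semianalytic, since it consists of analytic equations and equalities between ranks of analytic matrices. So the set
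$$
\Sigma:=\{(x,\tau)\text{ admissible}:\ x\in Y_1,\ \delta_1(x)\neq0,\ H(x,w(\tau))\neq0\}
$$
is semianalytic.

\step{2}{For each $x$, the closure of the fiber $\Sigma_x$ does not contain $\tau=0$.}
Otherwise the curve selection lemma gives an analytic arc $\tau_t$ with $\tau_0=0$ and $\tau_t\in\Sigma_x$ for $t>0$. Let $p_t$ be the $1$-jet of $\gamma_{x,\tau_t}$ at $0$. By Lemma \ref{jets}, $\partial_tp_t\in\D(p_t)$ and $\dim\D(p_t)=r$. The fields $\zeta_1^{(1)},\ldots,\zeta_r^{(1)}$ are independent near $p_0=(x,\id)$. So for small $t\geq0$
\begin{equation}\label{ode}
\partial_tp_t=\sum_{j\leq r}\alpha_j(t)\zeta_j^{(1)}(p_t)
\end{equation}
with $\alpha_j$ continuous.

The points $p(x,b)$, for $b$ near $0$, form an $r$-dimensional manifold $\Lambda$ on which $\pi$ is injective. Apply Lemma \ref{jets} to the germs $z\mapsto\psi_b(x+z)$, with $b$ running along segments. We find that $T\Lambda\subset\D$ and that $\dim\D=r$ along $\Lambda$. Hence the fields $\zeta_j^{(1)}$ are tangent to $\Lambda$, and \eqref{ode} gives $p_t\in\Lambda$ for small $t$. The point $p(x,\beta(x,w(\tau_t)))$ also lies in $\Lambda$. It has the same image under $\pi$ as $p_t$, because $\pi H=0$. So the two points coincide. This says $H(x,w(\tau_t))=0$, a contradiction.

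\step{3}{There are $\delta_2\notin\gtp$, $C>0$ and an integer $\nu\geq1$ such that, for $x$ near $0$,}
\begin{equation}\label{loj}
(x,\tau)\in\Sigma\quad\Longrightarrow\quad|\delta_2(x)|^\nu\leq C|\tau|.
\end{equation}
The function $x\mapsto\min\{1,{\rm dist}(0,\Sigma_x)\}$ on $Y_1$ is subanalytic, so its points of discontinuity form a set of dimension $<d$. By Step 2 the function is positive. Hence it is discontinuous at each point of the semianalytic set $\{x:\ (x,0)\in\cl(\Sigma)\}$. The germ of this set therefore lies in an analytic germ of dimension $<d$, and some $\delta_2\notin\gtp$ vanishes on it. Now \eqref{loj} is \L ojasiewicz's inequality on $\cl(\Sigma)$.

\step{4}{Construction of $\theta$.}
Put $\delta:=\delta_0\delta_1\delta_2\notin\gtp$ and $Z:=Y\cap\{\delta=0\}$. Let $\varphi\in\G$ be such that $\varphi-\id$ is flat on $Z$. By (M3) there is a smooth map $v$, flat on $\{\delta=0\}$, such that $\varphi-\id-v$ is flat on $Y$. By (M2) the formula
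$$
\delta_1(x)^2\,\tau_x(z)=\sum_{|\alpha|\leq k}\partial^\alpha v(x)\frac{z^\alpha}{\alpha!}
$$
defines a smooth map $x\mapsto\tau_x$ that is flat on $\{\delta=0\}$. In particular it is divisible by $\delta^{\nu+1}$.

Let $x\in Y\setminus Z$ be close to $0$. Then $\gamma_{x,\tau_x}$ is the Taylor polynomial of degree $k$ of $z\mapsto\varphi(x+z)$, so $(x,\tau_x)$ is admissible. As $\delta(0)=0$, we have $C|\tau_x|<|\delta_2(x)|^\nu$. By \eqref{loj} it follows that $H(x,w(\tau_x))=0$. The smooth map $b(x):=\beta(x,w(\tau_x))$ is flat on $\{\delta=0\}$, and we have shown that
\begin{equation}\label{match}
p(x,b(x))=(\varphi(x),D\varphi(x))\qquad\text{for }x\in Y\setminus Z.
\end{equation}

Set $a:=b-\sum_ig_i\,N_ib$. By (M2) this map is smooth and flat on $\{\delta=0\}$. On $Y\setminus Z$ we have $a=b$ and $N_ia=0$. Define $\theta(x):=\psi_{a(x)}(x)$. The maps $x\mapsto\psi_{ta(x)}(x)$ form a $\Theta$-homotopy from $\id$ to $\theta$, and $\theta-\id$ is flat on $Z$. So $\theta\in\G$, and $\theta$ and $\varphi$ have the same $1$-jets on $Z$.

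By \eqref{match} they coincide on the manifold $Y\setminus Z$, hence so do their derivatives along it. At its points we also have $D\theta(x)N_i=D\psi_{b(x)}(x)N_i=D\varphi(x)N_i$. By \eqref{piece} the vectors $N_i$ span a complement of the tangent space of $Y\setminus Z$, so the $1$-jets agree there too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
We prove by noetherian induction on $Y$: \emph{each $\varphi\in\G$ is homotopic to some $\varphi'\in\G$ such that $\varphi'-\id$ is flat on $Y$}. For $Y=\{0\}$ this follows from Lemma \ref{log} and \eqref{left}. For $Y\neq\{0\}$, we may assume by induction that $\varphi-\id$ is flat on the germ $Z$ of Lemma \ref{first}. By that lemma and \eqref{left}, we may next assume that $\varphi$ has the $1$-jet of the identity along $Y$. Lemma \ref{log} and \eqref{left} complete the inductive step. For $Y=\R^n$ we obtain $\varphi\sim\id$.
\end{proof}

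\section{From local to global analytic sections}\label{s4}

\begin{thm}\label{global}
Let $E\to M$ and $\V$ be as in \ref{hom}, and let $s$ be a smooth section over $M$. Assume that near each point of $M$ the section $s$ is $\V$-homotopic to an analytic section. Then the same holds near each compact subset of $M$.
\end{thm}

We only need this for isomorphisms of systems, but the induction in the proof requires the general statement.

\subsection{Flows}\label{flows}
Let $\xi_1,\ldots,\xi_m$ generate $\V$ on an open set $E_0\subset E$. By Theorem A such sections exist if $E_0$ is relatively compact. By Theorem B we have $[\xi_i,\xi_j]=\sum_kc_{ij}^k\xi_k$ with $c_{ij}^k\in\an(E_0)$. For $a\in\R^m$ put $\xi_a:=\sum_ja_j\xi_j$. Let $\Phi(e,a)$ be the image of $e$ under the time-one flow of $\xi_a$ in $E_0$, whenever it is defined.

\begin{lem}\label{var}
Let $z(t,\lambda)\in E_0$ and $u(t,\lambda)\in\R^m$ be smooth, with $\partial_tz=\xi_u(z)$ and $z(0,\lambda)$ constant. Then $\partial_\lambda z=\xi_w(z)$, where $w$ solves the linear equation
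$$
\partial_tw_k=\partial_\lambda u_k+\sum_{i,j}c_{ij}^k(z)w_iu_j,\qquad w(0,\lambda)=0.
$$
\end{lem}
\begin{proof}
In coordinates $[\xi_i,\xi_j]=D\xi_j\,\xi_i-D\xi_i\,\xi_j$. Hence both $\partial_\lambda z$ and $\xi_w(z)$ solve $\partial_tv=\xi_{\partial_\lambda u}(z)+\sum_ju_jD\xi_j(z)v$. Both vanish at $t=0$.
\end{proof}

Taking $u$ independent of $t$, we get $\partial\Phi/\partial a_l=\sum_kR_{kl}\,\xi_k(\Phi)$ for an analytic matrix $R(e,a)$ with $R(e,0)=\id$. Let $G\subset E_0\times\R^m$ be the open set where $\Phi$ is defined and $R$ is invertible. The fields $\widetilde\xi_j:=\sum_l(R^{-1})_{lj}\,\partial/\partial a_l$ on $G$ satisfy $d\Phi(\widetilde\xi_j)=\xi_j\circ\Phi$.

For small $c\in\R^m$ let $(e,\mu(e,a,c))$ be the image of $(e,a)\in G$ under the time-one flow of $\sum_jc_j\widetilde\xi_j$. The map $\mu$ is analytic and
\begin{equation}\label{mu}
\Phi(e,\mu(e,a,c))=\Phi(\Phi(e,a),c),\quad\mu(e,a,0)=a,\quad\partial_c\mu(e,a,0)=R(e,a)^{-1}.
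\end{equation}

\begin{lem}\label{small}
Let $s_t$ be a $\V$-homotopy near a compact set $K$, from an analytic section $s_0$ to $s=s_1$. Assume that $s_t(K)\subset E_0$ for all $t$. Then there are a neighborhood $V$ of $K$ and smooth maps $b_\nu:V\to\R^m$, tending to $0$ uniformly with all their derivatives, such that the sections $x\mapsto\Phi(s(x),b_\nu(x))$ are analytic on $V$.
\end{lem}
\begin{proof}
Using a partition of unity, write $\partial_ts_t(x)=\xi_{u(x,t)}(s_t(x))$ for $x$ near $\cl(V)$, where $V$ is a small relatively compact neighborhood of $K$. Choose analytic maps $u_\nu$ that tend to $u$ with all derivatives on $\cl(V)\times[0,1]$. For $\nu$ large and $\lambda\in[0,1]$ solve
$$
\partial_tz=\xi_{u+\lambda(u_\nu-u)}(z),\qquad z(x,0,\lambda)=s_0(x).
$$
Then $z(x,1,0)=s(x)$, and $z(x,1,1)$ is analytic in $x$. By Lemma \ref{var} we have $\partial_\lambda z(x,1,\lambda)=\xi_{w_\nu(x,\lambda)}(z(x,1,\lambda))$, and $w_\nu\to0$ with all derivatives.

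Now solve $\partial_\lambda b=R(s(x),b)^{-1}w_\nu(x,\lambda)$ with $b(x,0)=0$. For $\nu$ large the solution exists for $\lambda\in[0,1]$, and it tends to $0$ with all derivatives. The curves $\Phi(s(x),b(x,\lambda))$ and $z(x,1,\lambda)$ satisfy the same differential equation with the same initial value. So $b_\nu(x):=b(x,1)$ has the stated properties.
\end{proof}

\subsection{Proof of Theorem \ref{global}}
Every compact set lies in a finite subcomplex of a triangulation of $M$. So it suffices to treat subsets $K\subset M$ homeomorphic to a finite simplicial complex. We use induction on $d:=\dim K$, \emph{for all data $(M,E,\V,s)$ at once}. The case $d=0$ is the hypothesis, so let $d\geq1$.

\step{1}{Decomposition of $K$.}
Subdivide $K$ so that $s$ is homotopic to an analytic section near each closed simplex. Apply the induction hypothesis to the $(d-1)$-skeleton and cut off the resulting homotopy. We may then assume that $s$ is analytic on an open neighborhood $U_1$ of that skeleton.

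Inside each open $d$-simplex choose a slightly smaller closed $d$-simplex. Let $K_2$ be their disjoint union, and let $K_1$ be the complement in $K$ of their interiors. We can arrange that $K_1\subset U_1$. The set $L:=K_1\cap K_2$ is a disjoint union of $(d-1)$-spheres.

Near $K_2$ the section $s$ is homotopic to an analytic one. Choose a relatively compact $E_0$ that contains $s(K)$ and the trace of this homotopy over $K_2$. Apply Lemma \ref{small}, fix a large $\nu$, and put $y:=\Phi(s,b_\nu)$ and $a:=-b_\nu$. On an open neighborhood $U_2$ of $K_2$ the section $y$ is analytic, $(y(x),a(x))\in G$, and
\begin{equation}\label{lift}
s(x)=\rho(x,a(x)),\qquad\text{where }\rho(x,\alpha):=\Phi(y(x),\alpha).
\end{equation}

\step{2}{We can change $a$, keeping \eqref{lift} and $(y,a)\in G$, so that it is analytic near $L$.}
Put $M':=U_1\cap U_2$ and $E':=\{(x,\alpha)\in M'\times\R^m:\ (y(x),\alpha)\in G\}$. Let $\gta$ be the pull-back under $\rho$ of the ideal of the analytic submanifold $s(M')$. Let $\V'$ be the sheaf of vertical analytic fields on $E'$ that preserve $\gta$. It is coherent and closed under brackets. Over $M'$, condition \eqref{lift} says that $a^*\gta=0$. By Lemma \ref{inv} this persists along $\V'$-homotopies.

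We claim: \emph{near each $x_0\in M'$ the section $a$ is $\V'$-homotopic to an analytic section}.

The equation $\rho(x,\alpha)=s(x)$ is analytic, and the Taylor series of $a$ at $x_0$ solves it. By Artin's theorem it has an analytic solution $a_0$ with $a_0(x_0)=a(x_0)$. By \eqref{mu} we can write $a(x)=\mu(y(x),a_0(x),c(x))$ near $x_0$, with $c$ smooth and $c(x_0)=0$. It follows that $\Phi(s(x),c(x))=s(x)$. In local coordinates
$$
\Phi(e,c)-e=\int_0^1\xi_c(\Phi(e,tc))\,dt=\Big(\int_0^1\partial_e\Phi(e,tc)\,dt\Big)\xi_c(e),
$$
and the matrix is invertible for small $c$. Therefore $\sum_jc_j(x)\xi_j(s(x))=0$.

By (M1) we have $c=\sum_i\lambda_ir_i$, where the $\lambda_i$ are smooth and the $r_i=(r_{ij})_j$ are analytic relations among the vectors $\xi_j(s(x))$. Consider the vertical fields $\kappa_i:=\sum_jr_{ij}(x)\widetilde\xi_j(y(x),\alpha)$ on $E'$. The field $\kappa_i$ is $\rho$-related to $\sum_jr_{ij}\xi_j$, which vanishes on $s(M')$. Hence $\kappa_i$ preserves $\gta$. The path $t\mapsto\mu(y(x),a_0(x),tc(x))$ goes from $a_0$ to $a$ and has velocity $\sum_i\lambda_i\kappa_i$. This proves the claim.

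By the induction hypothesis for $(M',E',\V',a)$, the section $a$ is $\V'$-homotopic near $L$ to an analytic section. Cutting off this homotopy completes Step 2.

\step{3}{Gluing.}
Replace $U_1\supset K_1$ and $U_2\supset K_2$ by relatively compact open subsets, so small that $a$ is analytic on $U_1\cap U_2$ (see \ref{man}) and that $s$ maps the closure of $V:=U_1\cup U_2$ into $E_0$. For small $\veps>0$ put
$$
W:=V\times\{b\in\R^m:\ |b|<\veps\},\qquad\sigma(x,b):=\Phi(s(x),b).
$$
By \eqref{mu} the map $h(x,b):=(x,\mu(y(x),a(x),b))$ is a smooth open embedding of the part of $W$ over $U_2$ into $U_2\times\R^m$, and $\sigma=\rho\circ h$ there.

Give $W$ the product analytic structure over $U_1$, and the structure pulled back by $h$ over $U_2$. The two agree over $U_1\cap U_2$, where $h$ is analytic. For the resulting analytic structure on $W$, both $\sigma$ and the projection $\pr:W\to V$ are analytic.

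Approximate the smooth map $x\mapsto(x,0)$ by an analytic map $\iota:V\to W$, so closely that $\pr\circ\iota$ is a diffeomorphism of $V$. Then $\iota\circ(\pr\circ\iota)^{-1}$ is an analytic section of $W$. It has the form $x\mapsto(x,b(x))$ with $b$ smooth. So the section $x\mapsto\Phi(s(x),b(x))$ of $E$ is analytic, and $\Phi(s(x),tb(x))$ is a $\V$-homotopy over $V$ from $s$ to it.\qed

\section{Existence and uniqueness of analytic structures}\label{s5}

\subsection{Existence}

\begin{prop}\label{approx}
Let $\varphi:(M,\Sy)\to(M',\Sy')$ be a smooth isomorphism of analytic systems and let $K\subset M$ be compact. Then $\varphi$ is a limit of smooth isomorphisms that are analytic near $K$ and equal to $\varphi$ outside a fixed compact set.
\end{prop}
\begin{proof}
By Theorems \ref{local} and \ref{global}, $\varphi$ is $\Theta_{\Sy'}$-homotopic near $K$ to an analytic map. Let $V$ and $b_\nu$ be as in Lemma \ref{small}. Let $\chi$ be a smooth function with compact support in $V$ that equals $1$ near $K$. The maps $\varphi_\nu:=\Phi(\varphi,\chi b_\nu)$, extended by $\varphi$, are analytic near $K$. They are $\Theta_{\Sy'}$-homotopic to $\varphi$, so $\varphi_\nu^*\Sy'=\Sy$. They tend to $\varphi$, so they are diffeomorphisms for $\nu$ large.
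\end{proof}

An analytic structure is \emph{adapted} to a system if the system is analytic for it.

\begin{prop}\label{extend}
Let $\Sy$ be a locally analytic system on a smooth manifold $M$, and let $C\subset M$ be closed (possibly empty). Given an adapted analytic structure on a neighborhood of $C$, there is an adapted analytic structure on $M$ that agrees with it on the interior of $C$.
\end{prop}
\begin{proof}
Choose compact sets $K_1,K_2,\ldots$ whose interiors cover $M$, such that each $K_i$ lies in an open set $U_i$ with an adapted structure $\A_i$. Put $C_0:=C$ and $C_i:=C_{i-1}\cup K_i$.

Assume that an adapted structure $\A$ is given on an open neighborhood $V$ of $C_{i-1}$. The identity $(V\cap U_i,\A)\to(V\cap U_i,\A_i)$ is a smooth isomorphism of analytic systems. By Proposition \ref{approx} there is a compactly supported automorphism $h$ of $(V\cap U_i,\Sy)$ that is analytic from $\A$ to $\A_i$ near $C_{i-1}\cap K_i$. Extend $h$ by the identity to $U_i$. The structure $h^*\A_i$ on $U_i$ is adapted, and it agrees with $\A$ near $C_{i-1}\cap K_i$. After shrinking $V$ and $U_i$ as in \ref{man}, the two structures glue to an adapted structure near $C_i$.

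This step leaves the structure unchanged near $C_{i-1}$. So the structures obtained on the interiors of the sets $C_i$ define a structure on $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Let $\A$ be an adapted structure on $M$, given by Proposition \ref{extend}. Approximate the identity by a diffeomorphism $\varphi$ that is analytic from the original structure to $\A$. Then $\varphi^*\Sy$ is analytic for the original structure.
\end{proof}

\subsection{Uniqueness}
On a non-compact manifold $\Theta_\Sy$ need not have finitely many global generators. The following substitute is enough.

\begin{lem}\label{span}
Let $\Theta$ be a coherent sheaf of vector fields on a real analytic manifold $P$. There are finitely many global sections of $\Theta$ whose values span $\Theta(x):=\{\xi(x):\ \xi\in\Theta_x\}$ at each $x\in P$.
\end{lem}
\begin{proof}
Let $x_1,\ldots,x_N$ be the components of an analytic embedding of $P$. They extend, together with $\Theta$, to a Stein complexification $\widetilde P$ invariant under conjugation. Apply Theorem A there and take real and imaginary parts. We obtain countably many sections $\xi_j$ that generate $\Theta$ and extend holomorphically to $\widetilde P$.

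Choose $\veps_j>0$ such that the series $\eta_i:=\sum_j\veps_j(\xi_jx_i)\,\xi_j$ converge uniformly on compact subsets of $\widetilde P$. By Cartan's theorem on the closure of submodules, each $\eta_i$ is a section of $\Theta$. If a covector $\omega=\sum_i\omega_idx_i$ at $x$ annihilates all $\eta_i(x)$, then $0=\sum_i\omega_i\,\omega(\eta_i)=\sum_j\veps_j\,\omega(\xi_j)^2$. So $\omega$ annihilates $\Theta(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
The assertion about compact manifolds is Proposition \ref{approx}. In general, let $\varphi:(M,\Sy)\to(M',\Sy')$ be a smooth isomorphism. Let $\A_0$ be the analytic structure of $M$, and let $\A_1$ be the pull-back of that of $M'$.

On $M\times\R$ consider the locally analytic system formed by $\pr^*\Sy$ and the function $t$. The product structure $\A_0\times\R$ is adapted on $\{t<\frac12\}$, and $\A_1\times\R$ is adapted on $\{t>\frac12\}$. By Proposition \ref{extend} there is an adapted structure on $M\times\R$ that agrees with these for $t<\frac13$ and for $t>\frac23$. We use this structure from now on.

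Let $\Theta:=\Theta_{\pr^*\Sy}$ and let $\eta_i$ be as in Lemma \ref{span}. The smooth field $\partial_t$ preserves $\pr^*\Sy$, so by \ref{hom} its value at each point $x$ lies in $\Theta(x)$. Fix a complete product metric on $M\times\R$. A partition of unity gives smooth functions $\alpha_i$ with $|\sum_i\alpha_i\eta_i-\partial_t|<\frac12$, and by approximation we may take them analytic.

Put $\eta:=\sum_i\alpha_i\eta_i$. The analytic section $\eta/\eta(t)$ of $\Theta$ is bounded, hence complete. Its flow preserves $\pr^*\Sy$ and at time $t$ maps $M\times\{0\}$ onto $M\times\{t\}$. This defines a smooth family $h_t$ of automorphisms of $\Sy$ such that $h_0=\id$ and $h_1$ is analytic from $\A_0$ to $\A_1$. The isotopy $\varphi\circ h_t$ ends at an analytic isomorphism.
\end{proof}

\subsection{Coherent sets}

\begin{lem}\label{ambient}
Let $X\subset M$ be as in Theorem \ref{sets}(i). Then the sheaf $\I(X)$ of smooth functions vanishing on $X$ is locally analytic. Under the hypotheses of Theorem \ref{nashsets} it is locally Nash.
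\end{lem}
\begin{proof}
Let $\alpha:(Y,0)\to(X,x)$ be a germ of diffeomorphism, with $Y\subset\R^e$ coherent. Replacing $\R^e$ by a minimal analytic submanifold that contains the germ $Y_0$, we may assume that the ideal of $Y_0$ lies in $\gtm_0^2$. In the algebraic case this ideal is generated by Nash germs \cite[8.6.9]{bcr}. The reduction can then be made with a Nash submanifold and Nash coordinates, and the ideal still has Nash generators.

Extend $\alpha$ and its inverse $\beta$ to smooth maps of the ambient spaces. By (M4), $\beta\circ\alpha-\id$ vanishes to second order at $0$, so $\alpha$ is an immersion there. In a suitable smooth chart of $M$ we thus have $X=Y\times\{0\}$ near $x$. Now apply (M4) to this coherent set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sets}]
(i) By Lemma \ref{ambient} and Theorem \ref{exist}, after a small diffeomorphism we have $\I(X)=I\sm$ with $I$ coherent. Then $X$ is the zero set of $I$. By (M1) the sheaf of analytic functions vanishing on $X$ is $\I(X)\cap\an=I$, so $X$ is coherent.

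(ii) We may assume that the two sets are closed coherent subsets $X\subset\R^n$ and $X'\subset\R^k$. Extend a diffeomorphism $X\to X'$ and its inverse to smooth maps $\alpha:\R^n\to\R^k$ and $\beta:\R^k\to\R^n$. The diffeomorphism
$$
(x,y)\mapsto(x-\beta(y+\alpha(x)),\,y+\alpha(x))
$$
of $\R^{n+k}$ takes $X\times\{0\}$ onto $\{0\}\times X'$. So it is an isomorphism between their sheaves of smooth ideals, which are analytic by (M4). Apply Theorem \ref{unique}.
\end{proof}

\begin{example}[An analytic set that no diffeomorphism makes $C$-analytic]\label{ex}
We combine Whitney's four sheets with an umbrella in the style of Cartan \cite{c}. Let $g(t):=(1-t^2)e^{1/(t-2)}$ for $t<2$, and let $X:=X_0\cup X_1\subset\R^3$, where
$$
X_0:=\{xy(y-x)(y-(2+e^t)x)=0\},\qquad X_1:=\{y^2=g(t)x^2,\ t<2\}.
$$
For $t>1$ the set $X_1$ lies in the $t$-axis, which lies in $X_0$. So $X$ is analytic.

Suppose that $\varphi$ is a smooth diffeomorphism of $\R^3$ onto an analytic manifold, and that an analytic function $f\not\equiv0$ vanishes on $\varphi(X)$. By (M5) the images of the four sheets of $X_0$ are analytic surfaces. They meet along an analytic curve $A$ and define four analytic line subbundles of its normal bundle. Their cross-ratio $2+e^t$ is analytic on $A$, so $t$ is an analytic coordinate on $A$.

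Trivialize the normal bundle analytically so that the first three lines have slopes $\infty,0,1$. The initial form of $f$ along $A$ gives a non-zero polynomial $P(t,\lambda)$ in the slope $\lambda$, with coefficients analytic on $\R$. It satisfies $P(t,\sqrt{g(t)})=0$ for $|t|<1$. Write $P(t,\lambda)P(t,-\lambda)=\lambda^{2k}Q(t,\lambda^2)$ with $Q(t,0)\not\equiv0$. By analytic continuation $Q(t,g(t))=0$ for all $t<2$. Hence $Q(t,0)=O(|g(t)|)$ as $t\to2^-$. So $Q(t,0)$ vanishes to infinite order at $t=2$, a contradiction.
\end{example}

\section{Algebraization}\label{s6}

We treat two cases together. Either $\K=\R$ and $K$ is a compact connected real analytic manifold, or $\K=\C$ and $K$ is a closed ball in $\C^n$. Let $B$ be as in \ref{rings}. Let $\Sy$ consist of a map $F\in B^p$ and finitely many ideals $I_j\subset B$. We assume:
\begin{itemize}
\item[(N)] At each $x\in K$ there are analytic coordinates in which the components of $F$, and suitable generators of the ideals $I_j\an_x$, are Nash germs. That is, they are algebraic over the ring of polynomials.
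\end{itemize}

List the components of $F$ and generators of all the $I_j$ as $f_1,\ldots,f_r$. If $f_i$ is listed as a component of $F$, put $A_i:=\varnothing$. If it is listed as a generator of $I_j$, let $A_i$ be the set of indices of the generators of $I_j$. Choose analytic vector fields $D_1,\ldots,D_m$ near $K$ that span each tangent space, and put $g_{ik}:=D_kf_i$. For a $\K$-algebra $C$ we denote by $\Omega_C$ its module of K\"ahler differentials over $\K$, in the purely algebraic sense.

\subsection{A linear form of local algebraicity}

\begin{lem}\label{kahler}
There are $\omega_k,\eta_{ih}\in\Omega_B$ such that, for all $i$,
\begin{equation}\label{r1}
df_i=\sum_kg_{ik}\,\omega_k+\sum_{h\in A_i}f_h\,\eta_{ih}.
\end{equation}
\end{lem}
\begin{proof}
Let $Q$ be the cokernel of the map $B^m\to\bigoplus_iB/(f_h:\ h\in A_i)$ given by the matrix $(g_{ik})$. We must show that the class of $(df_i)_i$ in $Q\otimes_B\Omega_B$ vanishes. By faithful flatness we may check this after tensoring with $\an_x$, for each $x\in K$.

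By (P), $\an_x$ is a filtered colimit of smooth $B$-algebras $C$. For each of them the map $\Omega_B\otimes_BC\to\Omega_C$ is split injective. Hence
$$
Q\otimes_B\Omega_B\otimes_B\an_x\to Q\otimes_B\Omega_{\an_x}
$$
is injective, and it suffices to solve \eqref{r1} in $\Omega_{\an_x}$.

By (P), applied to $\K\to\an_x$, the module $\Omega_{\an_x}$ is flat, hence torsion free. Let $z_1,\ldots,z_n$ be coordinates as in (N), and consider the derivation
$$
\nabla:\an_x\to\Omega_{\an_x},\qquad\nabla f:=df-\sum_l\frac{\partial f}{\partial z_l}\,dz_l.
$$
It annihilates the polynomials in $z$. If $f$ is a Nash germ with minimal polynomial $P(z,T)$, then $\partial_TP(z,f)\,\nabla f=0$ and $\partial_TP(z,f)\neq0$, so $\nabla f=0$. Consequently $\nabla F=0$ and $\nabla(I_j\an_x)\subset I_j\Omega_{\an_x}$. Write $\partial/\partial z_l=\sum_k\alpha_{lk}D_k$. Then \eqref{r1} holds in $\Omega_{\an_x}$ with $\omega_k:=\sum_l\alpha_{lk}\,dz_l$.
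\end{proof}

\subsection{A stable map to an algebraic variety}\label{stable}
Each derivation $D_l$ of $B$ defines a $B$-linear form on $\Omega_B$. Let $e_{kl},e_{ihl}'\in B$ be its values at $\omega_k$ and $\eta_{ih}$. Applying it to \eqref{r1}, we get
\begin{equation}\label{r2}
g_{il}=\sum_kg_{ik}\,e_{kl}+\sum_{h\in A_i}f_h\,e_{ihl}'.
\end{equation}

By (P), $B$ is a filtered colimit of smooth $\K$-algebras $C$, and $\Omega_B$ is the colimit of the modules $\Omega_C$. So for some $C$ all the terms of \eqref{r1} and \eqref{r2} lift to $C$ and $\Omega_C$, in such a way that both identities still hold. We mark these lifts with a tilde.

Let $W\subset\K^q$ be the manifold of $\K$-points of the smooth affine variety $\operatorname{Spec}C$. The polynomials $\widetilde f_i$ define a system $\widetilde\Sy$ on $W$. The homomorphism $C\to B$ defines an analytic map $s$ from a neighborhood of $K$ to $W$, and $s^*\widetilde\Sy=\Sy$. Viewing $\widetilde\omega_k$ as a $1$-form on $W$, we have
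\begin{equation}\label{r3}
\widetilde\omega_k(D_ls)=e_{kl}=\widetilde e_{kl}\circ s.
\end{equation}

\begin{lem}\label{moser}
Let $s_t$, $t\in[0,1]$, be an analytic family of maps from a neighborhood of $K$ to $W$, with $s_0=s$. In the complex case fix a smaller concentric ball $K'$, and in the real case put $K':=K$. If the family is close enough to the constant family $s$ on $K\times[0,1]$, there is an analytic open embedding $\psi$ of a neighborhood of $K'$ into $K$ such that $\psi^*s_1^*\widetilde\Sy=\Sy$. Moreover, $\psi$ tends to the identity as the family tends to $s$.
\end{lem}
\begin{proof}
Let $P(x,t)$ be the sum of the identity matrix and the matrix with entries $\widetilde\omega_k(D_ls_t)-\widetilde e_{kl}\circ s_t$. By \eqref{r3} it is close to the identity, hence invertible. Modulo the ideal generated by the functions $\widetilde f_h\circ s_t$ with $h\in A_i$, the lifts of \eqref{r1} and \eqref{r2} give
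$$
\partial_t(\widetilde f_i\circ s_t)\equiv\sum_k(\widetilde g_{ik}\circ s_t)\,\widetilde\omega_k(\partial_ts_t),\qquad
D_l(\widetilde f_i\circ s_t)\equiv\sum_k(\widetilde g_{ik}\circ s_t)\,P_{kl}.
$$
Define $\alpha(x,t)$ by $P\alpha=(\widetilde\omega_k(\partial_ts_t))_k$. The analytic field $\partial_t-\sum_l\alpha_lD_l$ annihilates the map and preserves the ideals of the pull-back of $\widetilde\Sy$ under $(x,t)\mapsto s_t(x)$. As $\alpha$ is small, the flow of this field is defined near $K'\times\{0\}$ up to time $1$. The argument of Lemma \ref{inv} shows that its time-one map $\psi$ has the stated properties.
\end{proof}

\subsection{Proofs of the algebraization theorems}

\begin{proof}[Proof of Theorem \ref{nash}]
We may assume that $M$ is connected and, by Theorem \ref{exist}, that $\Sy$ is analytic. By compactness only finitely many of its ideals are proper, and by Theorem A each has finitely many global generators. By Lemma \ref{artin} condition (N) holds with $K=M$.

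Let $s:M\to W$ be as in \ref{stable}, and let $\varrho$ be a Nash retraction onto $W$ defined near $s(M)$ \cite[8.9.5]{bcr}. Approximate $s$ on $M$ by a polynomial map $T:\R^n\to\R^q$, and put $s_t:=\varrho((1-t)s+tT)$. The map $s_1=\varrho\circ T$ is Nash. By Lemma \ref{moser} there is an analytic diffeomorphism $\psi$ of $M$, close to the identity, such that $(\psi^{-1})^*\Sy=s_1^*\widetilde\Sy$. This system is Nash.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nashsets}]
By Lemma \ref{ambient} and Theorem \ref{nash}, a small diffeomorphism of $\sph^n$ takes $X$ onto the zero set of a Nash map $f:\sph^n\to\R^r$. The Artin--Mazur theorem \cite[8.4.4]{bcr} provides a non-singular algebraic set $V$, a Nash diffeomorphism $\sigma$ of $\sph^n$ onto an open subset of $V$, and a polynomial map $g$ on $V$ with $f=g\circ\sigma$. As $\sigma(\sph^n)$ is compact, $\sigma(f^{-1}(0))$ is open and closed in the algebraic set $g^{-1}(0)$.
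\end{proof}

\begin{proof}[Proof of Theorem \ref{stein}]
Only (i) $\Longrightarrow$ (ii) needs a proof. Let $U\subset X$ be open and relatively compact. Replace $X$ by a relatively compact Stein neighborhood of $\cl(U)$. Its embedding dimension is bounded, so by \cite{na} we may assume that $X$ is a closed subspace of $\C^n$. Choose concentric closed balls $K'\subsetneq K$ such that $U$ lies in the interior of $K'$. Let $\Sy$ consist of the ideal of $X$ in $B$. The argument of Lemma \ref{ambient}, with holomorphic maps in place of smooth ones, shows that (N) holds.

Let $s$ and $W\subset\C^q$ be as in \ref{stable}. As $W$ is smooth and affine, its tangent bundle has an algebraic complement $N\subset W\times\C^q$. The map $\epsilon:N\to\C^q$, $(w,v)\mapsto w+v$, is \'etale on the complement $N'$ of the zero set of its Jacobian determinant. This is an affine Zariski neighborhood of the zero section. Let $\epsilon^{-1}$ be the inverse of $\epsilon$ near $s(K)$ that maps points of $W$ to the zero section. Put $\varrho:=\pr\circ\,\epsilon^{-1}$, where $\pr:N\to W$ is the projection.

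Approximate $s$ uniformly near $K$ by a polynomial map $T$, and put $s_t:=\varrho((1-t)s+tT)$. By Lemma \ref{moser}, $U$ is isomorphic to an open subset of the complex space defined by $s_1^*\widetilde\Sy$ in the interior of $K$.

The affine variety $V:=\{(x,\nu)\in\C^n\times N':\ T(x)=\epsilon(\nu)\}$ is \'etale over $\C^n$. So the section $x\mapsto(x,\epsilon^{-1}(T(x)))$ identifies the interior of $K$ with an open subset of $V$. Under this identification $s_1$ is the restriction of the regular map $(x,\nu)\mapsto\pr(\nu)$. Hence $U$ is isomorphic to an open subset of the closed subscheme of $V$ defined by the pull-back of $\widetilde\Sy$. As $U$ is reduced, we may replace this subscheme by its reduction, which is an affine variety.
\end{proof}

\end{document}
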